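\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\ff}{\mathfrak f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Landau--Lifshitz fluctuations for interacting particles]{Landau--Lifshitz fluctuations for interacting particles around three-dimensional Navier--Stokes flows}
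\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study dissipative particle dynamics, a momentum conserving system of interacting diffusions, under diffusive scaling in dimensions two and three. Around any smooth solution of the incompressible Navier--Stokes equation, and for as long as it stays smooth, the fluctuations of the empirical velocity converge to the solution of the linearized Landau--Lifshitz equation. The viscosity is explicit, and the noise obeys the fluctuation--dissipation relation. The flow need not be small. If $L$ is the side of the torus in units of the interaction range, the density may be anywhere between $L^{d-2}(\log L)^{50}$ and $o(L^{6-d})$. The proof combines a Korn inequality on the cloud of particles with a Feynman--Kac estimate whose integrability exponent varies in time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

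\section{Introduction}

This article concerns $N$ particles with positions in $\T^d=\R^d/\mathbb Z^d$ and velocities in $\R^d$, $d\in\{2,3\}$, which move according to
\begin{equation}\label{eq:dpd}
\begin{split}
\mathrm dX_i&=\eps^{-1}V_i\ud t,\\
\mathrm dV_i&=-\frac1{\eps^2N}\sum_{j\ne i}W_\eps(X_i-X_j)(V_i-V_j)\ud t+\eps F(t,X_i)\ud t
+\sqrt{\frac2{\eps^2N}}\sum_{j\ne i}\sigma_\eps(X_i-X_j)\ud B_{ij}.
\end{split}
\end{equation}
Here $B_{ij}=B_{ji}$, $i<j$, are independent real Brownian motions, independent of the initial data, and $F$ is a body force. The interaction is given by
\[
\sigma(x)=\vartheta(x)x,\qquad \sigma_\eps(x)=\eps^{-d/2}\sigma(x/\eps),\qquad W_\eps=\sigma_\eps\otimes\sigma_\eps ,
\]
with a radial weight $\vartheta$. Two particles thus exchange momentum, by friction and by noise, along the line that joins them. This is \emph{dissipative particle dynamics} (DPD) \cite{HK,EW}, at unit temperature and without conservative force.

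The scaling in \eqref{eq:dpd} is the diffusive one. Take the interaction range as the unit of length. Then the torus has side $L=\eps^{-1}$, the density is $n=N\eps^d$, and we observe times of order $L^2$.

Wang, Zhao and Zhu \cite{WZZ} proved a central limit theorem for the point vortex approximation of the 2D Navier--Stokes equation. That model is tied to the plane, and its noise comes from the sampling of the vorticity. For a physical fluid, Landau and Lifshitz \cite{LL} predicted that thermal agitation acts on the velocity as a white random stress, with intensity fixed by the viscosity. Deriving this from particles, away from equilibrium, is an old problem; see \cite{Spohn}. We carry out the derivation for \eqref{eq:dpd}. The empirical velocity and its fluctuation are
\begin{equation}\label{eq:xi}
u^N=\frac1{\eps N}\sum_{i=1}^NV_i\,\delta_{X_i},\qquad \xi^N=\sqrt\Lambda\,(\mathbf Pu^N-u),\qquad \Lambda=N\eps^2=nL^{d-2},
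\end{equation}
where $\mathbf P$ is the Leray projection and $u$ solves
\begin{equation}\label{eq:ns}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+F,\qquad \dv u=0,\qquad \textstyle\int p=0 .
\end{equation}

\subsection{Assumptions}
All limits are taken as $L\to\infty$, with $N=N(L)$.

\smallskip\noindent\textbf{(A1)-The kernel.} The function $\vartheta$ is smooth, radial, supported in the unit ball, and $\vartheta(0)\neq0$. The viscosity is
\begin{equation}\label{eq:nu}
\nu=\nu_0+\frac1{2\kappa},\qquad \kappa=\frac1d\int\vartheta^2|x|^2\ud x,\qquad \nu_0=\frac1{2d(d+2)}\int\vartheta^2|x|^4\ud x .
\end{equation}

\noindent\textbf{(A2)-The flow.} The functions $u,p,F$ are smooth on $[0,T]\times\T^d$ and satisfy \eqref{eq:ns}.

\smallskip\noindent\textbf{(A3)-Local equilibrium at time zero.} The pairs $(X_i(0),V_i(0))$ are independent with density $M(v-\eps u_0(x))$, where $M$ is the standard Gaussian density.

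\smallskip\noindent\textbf{(A4)-The density.} We have $L^{d-2}(\log L)^{50}\le n=o(L^{6-d})$.

\smallskip
The coefficients of \eqref{eq:dpd} are smooth and grow at most linearly, so there is a unique global solution.

\subsection{Main results}
The limit is the Landau--Lifshitz equation linearized at $u$,
\begin{equation}\label{eq:spde}
\partial_t\xi=\nu\Delta\xi-\mathbf P\dv(u\otimes\xi+\xi\otimes u)+\sqrt{2\nu}\,\mathbf P\dv\mathcal W ,
\end{equation}
where $\mathcal W$ is a matrix valued space-time white noise. For a smooth divergence free field $\varphi$ write
\[
S=\tfrac12(\nabla\varphi+\nabla\varphi^{\mathsf T}),\qquad \cA_t\varphi=\nu\Delta\varphi+\mathbf P(2Su_t).
\]
A solution of \eqref{eq:spde} is a continuous process of divergence free distributions such that
\begin{equation}\label{eq:weak}
\xi_t(\varphi)=\xi_0(\varphi)+\int_0^t\xi_s(\cA_s\varphi)\ud s+\cM_t(\varphi).
\end{equation}
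Here $\cM$ is a Wiener process with $\E\,\cM_t(\varphi)^2=2\nu t\|\nabla\varphi\|_{L^2}^2$.

\begin{theorem}\label{thm:main}
Assume \textbf{(A1)--(A4)}. For all sufficiently large $\gamma$, the process $\xi^N$ converges in law in $C([0,T];H^{-\gamma})$ to the unique solution of \eqref{eq:spde} for which $\xi_0$ is centered Gaussian, is independent of $\cM$, and satisfies $\E\,\xi_0(\varphi)^2=\|\varphi\|_{L^2}^2$.
\end{theorem}

The next statement shows how the strain of the flow turns the white thermal noise into a correlated field.

\begin{proposition}\label{prop:gauss}
Let $(\varphi_s)_{s\le t}$ solve $\partial_s\varphi_s+\cA_s\varphi_s=0$ with $\varphi_t=\varphi$. The limit $\xi$ is a centered Gaussian process, and
\[
\E\,\xi_t(\varphi)^2=\|\varphi\|_{L^2}^2-2\int_0^t\!\!\int_{\T^d}(\varphi_s\otimes\varphi_s):\nabla u_s\ud x\ud s .
\]
\end{proposition}

\begin{remark}
The centering in \eqref{eq:xi} is the exact solution of \eqref{eq:ns}, with the explicit viscosity \eqref{eq:nu}. For this centering we expect, but do not prove, that \textbf{(A4)} is optimal up to the logarithm. Formally, correlations change the viscosity by an amount of order $1/n$, and compressibility changes $u$ by an amount of order $\eps^2$. These are $o(\Lambda^{-1/2})$ exactly when $L^{d-2}\ll n\ll L^{6-d}$. The theorem does not cover fixed density, conservative forces, or the energy equation.
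\end{remark}

\subsection{Related literature}
For mean field systems with singular kernels, \cite{WZZ} deduced Gaussian fluctuations from the entropy bound of Jabin and Wang \cite{JW}. Recent extensions include log and Riesz gases \cite{DGR} and the 2D Vlasov--Poisson equation \cite{DJ}. In these works the kernel does not depend on $N$. Oelschl\"ager \cite{Oel} treated fluctuations of first order systems with a shrinking range.

The incompressible Navier--Stokes equation was derived from lattice gases by Esposito, Marra and Yau \cite{EMY} and by Quastel and Yau \cite{QY}, who also studied large deviations. Beltr\'an and Landim \cite{BL} used mesoscopic jumps. Fluctuations for the model of \cite{EMY} were identified in equilibrium by Benois, Esposito and Marra \cite{BEM}. For hard spheres, the fluctuating Boltzmann equation is known out of equilibrium \cite{BGSS1,OAI}, and hydrodynamic times have been reached in equilibrium \cite{BGSS2}. Gess, Heydecker and Wu \cite{GHW} start from the Landau--Lifshitz SPDE itself. Non-equilibrium fluctuations under diffusive scaling have mostly been established for one scalar conservation law; see Chang and Yau \cite{CY} and Jara and Menezes \cite{JM}. Formula \eqref{eq:nu} is the prediction of the kinetic theory of DPD \cite{MBE,GW}.

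The closest results are \cite{BEM}, where the density is fixed but the fluid is in equilibrium, and \cite{JM}, where the system is out of equilibrium but has no momentum. We know of no earlier derivation of \eqref{eq:spde} from particles around a non-constant flow.

\subsection{Methodology and difficulties}
In \cite{WZZ} the entropy is bounded, and the quadratic term in the equation for the fluctuations is small at each time. Neither feature is available here. The interaction has strength $L^2$ and involves $L^d$ Fourier modes. Bounding the entropy production at each time gives $L^d$ at best, whereas the central limit theorem requires $o(\sqrt\Lambda)$, and $\sqrt\Lambda=o(L^2)$.

The missing gain comes from the dissipation. The quadratic terms are divergences in the velocities, so they can be integrated by parts. The noise, however, only controls longitudinal velocity differences of neighboring particles. A Korn inequality on the cloud of particles (Lemma \ref{lem:korn}) converts this into control of an $H^1$ field. The quadratic terms then cost only an $H^{-1}$ norm of the fluctuations, whose square is of order $L^{d-2}$ up to a logarithm (Lemma \ref{lem:force}).

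The Korn inequality fails when the cloud has holes, and an entropy bound is too weak to exclude holes at all times. We therefore propagate an $L^q$ norm for a killed process (Proposition \ref{prop:fk}). The same estimate bounds the time integrals of the quadratic terms.

Several tools are borrowed. The comparison with a local equilibrium is due to Yau \cite{Yau}, and correctors for the viscous current appear in \cite{EMY}. The passage from a sharp entropy bound to fluctuations, through integration by parts and the Feynman--Kac formula, follows \cite{JM}. The use of the Donsker--Varadhan formula follows \cite{JW,WZZ}, and the moving exponent is that of Gross \cite{Gross}. The Korn inequality is a discrete relative of the one in \cite{Men}. It is proved by the familiar patching of local rigid motions, as in \cite{FJM}.

\subsection{Notations}
We write $z=(x,v)$, $Z=(z_1,\dots,z_N)$, $\mu_N=\frac1N\sum\delta_{z_i}$ and $\varrho_N=\frac1N\sum\delta_{x_i}$. Brackets $\la\cdot,\cdot\ra$ denote integration, and $\la v\ra=(1+|v|^2)^{1/2}$. In a function of $(z,z')$, a prime means evaluation at $z'$, and $W_\eps$ stands for $W_\eps(x-x')$. Constants never depend on $L$, which is assumed large. Set
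\[
R=(\log N)^2,\qquad A=L^{d-2}\log L+N\eps^4,\qquad H=(A\sqrt\Lambda)^{1/2}.
\]
By \textbf{(A4)}, $L^{d-2}(\log L)^{25}\le\sqrt\Lambda=o(L^2)$ and $n\ge\sqrt\Lambda(\log L)^{25}$. Since $N\eps^4=\Lambda/L^2$, this gives
\begin{equation}\label{eq:scales}
\log N\lesssim A\ll H\ll\sqrt\Lambda\ll\min\{L^2,\ nR^{-10}\}.
\end{equation}

We use the Hermite tensors $\mathsf H_2=v\otimes v-I$ and $\mathsf H_{ijk}=v_iv_jv_k-\delta_{ij}v_k-\delta_{ik}v_j-\delta_{jk}v_i$. The operator $\mathsf O=\Delta_v-v\cdot\nabla_v$ multiplies a Hermite polynomial of degree $k$ by $-k$. By isotropy,
\begin{equation}\label{eq:iso}
\int\vartheta^2x_ix_j=\kappa\delta_{ij},\qquad \int\vartheta^2x_ix_jx_kx_l=2\nu_0(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\end{equation}
A \emph{polynomial} means a polynomial in $v$ whose coefficients depend on $(t,x,L)$ and are bounded, with their $x$-derivatives, uniformly in $(t,L)$. Only a fixed finite number of these derivatives enters any constant below. We write $O_{\rm pol}(\eps^k)$ for $\eps^k$ times a polynomial of degree at most four.

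\subsection{Structure of the paper}
Section \ref{sec:est} constructs a reference law and compares the particle system with it. Section \ref{sec:limit} proves Theorem \ref{thm:main} and Proposition \ref{prop:gauss}. The Korn inequality is proved in Appendix \ref{sec:app}.

\section{Large Deviation Type Estimates}\label{sec:est}

Put $D_{ij}=\sigma_\eps(x_i-x_j)\cdot(\nabla_{v_i}-\nabla_{v_j})$. The generator of \eqref{eq:dpd} is
\[
\cL=\sum_i\big(\eps^{-1}v_i\cdot\nabla_{x_i}+\eps F(t,x_i)\cdot\nabla_{v_i}\big)+\frac1{\eps^2N}\sum_{i<j}\Big(D_{ij}^2-\sigma_\eps(x_i-x_j)\cdot(v_i-v_j)\,D_{ij}\Big).
\]
For $a=(a_1,\dots,a_N)\in(\R^d)^N$ let
\[
\cD(a)=\frac1{\eps^2N^2}\sum_{i<j}\big(\sigma_\eps(x_i-x_j)\cdot(a_i-a_j)\big)^2 .
\]
The carr\'e du champ of $\cL$ is $N\cD(\nabla_vw)$, where $\nabla_vw=(\nabla_{v_i}w)_i$.

\subsection{The reference law}
Let $f$ be a density with moments $\rho=\int f\ud v$ and $j=\int vf\ud v$. Its residual in the kinetic equation associated with \eqref{eq:dpd} is
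\[
\operatorname{Res}f=(\partial_t+\eps^{-1}v\cdot\nabla_x+\eps F\cdot\nabla_v)f-\eps^{-2}\dv_v\big(\Gamma(\nabla_vf+vf)-Jf\big),
\]
where $\Gamma=W_\eps*\rho$ and $J=W_\eps*j$.

\begin{lemma}\label{lem:hilbert}
Let $h_1=u\cdot v$ and $h_2=p+\big(\frac12u\otimes u-\frac1{2\kappa}\nabla u\big):\mathsf H_2$. There is a combination $h_3$ of the $\mathsf H_{ijk}$, with smooth coefficients, such that $h=1+\eps h_1+\eps^2h_2+\eps^3h_3$ satisfies
\[
\operatorname{Res}(Mh)=M\big(\eps^2r_2+O_{\rm pol}(\eps^3)\big),
\]
where $r_2$ is an even polynomial of degree at most four.
\end{lemma}

\begin{proof}
The moments of $Mh$ are $\rho=1+\eps^2p$ and $j=\eps u$. Since $W_\eps$ is even and $\dv u=0$, \eqref{eq:iso} gives $\Gamma=\kappa(1+\eps^2p)I+O(\eps^4)$ and $J=\eps\kappa u+\eps^3\nu_0\Delta u+O(\eps^5)$. We expand
\[
\frac{\operatorname{Res}(Mh)}M=\partial_th+\eps^{-1}v\cdot\nabla_xh-(\eps F+\eps^{-2}J)\cdot(v-\nabla_v)h-\eps^{-2}\big(\Gamma:\nabla_v^2h-v\cdot\Gamma\nabla_vh\big).
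\]
The coefficient of $\eps^{-1}$ is $-\kappa u\cdot v-\kappa\mathsf Oh_1=0$. The coefficient of $\eps^0$ is $(\nabla u-\kappa u\otimes u):\mathsf H_2-\kappa\mathsf Oh_2=0$. The coefficient of $\eps$ is
\[
\partial_th_1+v\cdot\nabla_xh_2-(F+\nu_0\Delta u)\cdot v-\kappa u\cdot(v-\nabla_v)h_2+\kappa ph_1+3\kappa h_3 .
\]
It has Hermite components of degrees one and three only. The operator $v-\nabla_v$ raises the Hermite degree by one, so the component of degree one is
\[
v\cdot\big(\partial_tu+\nabla p+\dv(u\otimes u)-\tfrac1{2\kappa}\Delta u-F-\nu_0\Delta u\big)=0 .
\]
We choose $h_3$ to cancel the component of degree three. The whole expression is invariant under $(\eps,v)\mapsto(-\eps,-v)$, so the coefficient of $\eps^2$ is even in $v$.
\end{proof}

We have $\frac12\le h\le2$ for $|v|\le4R$. Fix a smooth $\chi$ with $\mathbf 1_{|v|\le3}\le\chi\le\mathbf 1_{|v|\le4}$, and let $\chi_R=\chi(\cdot/R)$. From now on $f$ denotes the probability density given by
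\[
\log f=\chi_R\log(Mh)-(1-\chi_R)\la v\ra+c(t),
\]
and we put
\[
\ell=\nabla_v\log f,\qquad Q_t=f_t^{\otimes N},\qquad \eta=\mu_N-f .
\]
On $\{|v|\ge3R\}$ we have $f\lesssim e^{-|v|}$, and the derivatives of $\log f$ are bounded by a power of $R$. Integrals over this region of polynomially bounded functions against $f$ or $M$ are therefore $O(N^{-k})$ for every $k$. The same holds for their derivatives in $(t,x)$, and for $c(t)$ and $c'(t)$. Such terms are only ever multiplied by fixed powers of $N$. We call them \emph{negligible} and omit them. Up to negligible terms, $f$ has the moments and the residual of $Mh$.

On $\{|v|\le3R\}$ we have $|M(v-\eps u_0)/f_0-1|\lesssim\eps^2\la v\ra^3$, and $f\gtrsim M$ everywhere. Hence $\int M(v-\eps u_0)^2/f_0\le1+C\eps^4$. The initial law $P_0$ of the particles thus satisfies
\begin{equation}\label{eq:init}
\|\mathrm dP_0/\mathrm dQ_0\|_{L^2(Q_0)}\le e^{CA}.
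\end{equation}

\subsection{Large deviation type estimates}
For a measure $\alpha$ and a function $\phi$ on $\T^d$, let
\[
\|\alpha\|_*^2=\sum_{k\in\mathbb Z^d}\frac{|\hat\alpha(k)|^2}{\la k\ra^2\la\eps k\ra^2},\qquad \|\phi\|_\eps=\sum_{j\le2}\eps^j\|\nabla^j\phi\|_{L^2}.
\]
The norm dual to $\|\cdot\|_*$ satisfies
\begin{equation}\label{eq:dual}
\|\phi\|^*\asymp\|\phi\|_{H^1}+\eps\|\nabla^2\phi\|_{L^2}\lesssim\eps^{-1}\|\phi\|_\eps .
\end{equation}
Multiplication by a $C^2$ function is bounded for these norms, uniformly in $\eps$. Since $d\le3$, the Sobolev inequality at scale $\eps$ gives
\begin{equation}\label{eq:sob}
\int\sup_{B(x,\eps)}|\phi|^2\ud x\lesssim\|\phi\|_\eps^2 .
\end{equation}

Call a kernel $\cK(x,x')$ \emph{regular} if it vanishes for $|x-x'|>\eps$ and its derivatives of order $j\le4$ are $O(\eps^{-d-j})$. Examples are $W_\eps$ and $\eps^{-1}W_\eps(b(x)-b(x'))$ with $b$ smooth. By Schur's test, for $j\le2$ the adjoint of $\eps^j\nabla_x^j\cK$ maps $L^2$ boundedly into the space with norm $\|\cdot\|_\eps$. So \eqref{eq:dual} gives
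\begin{equation}\label{eq:ker}
\|\cK\alpha\|_\eps\lesssim\eps^{-1}\|\alpha\|_*,\qquad|\la\cK,\alpha\otimes\tilde\alpha\ra|\lesssim\eps^{-2}\|\alpha\|_*\|\tilde\alpha\|_* .
\end{equation}

We measure the fluctuations by
\[
\cN=1+N\sum_{|\beta|\le10}\|\eta^\beta\|_*^2,\qquad \eta^\beta(\mathrm dx)=\int_{\R^d}\chi_R\,\frac{v^\beta}h\,\eta(\mathrm dx,\mathrm dv).
\]
Call $P/h$ a \emph{weight} if $P$ is a polynomial of degree at most ten. Every polynomial of degree at most seven is a weight. We only use weights on $\{|v|\le3R\}$. If all $|v_i|\le3R$, then for weights $w_1,w_2$ and a regular kernel $\cK$,
\begin{equation}\label{eq:basic}
\sqrt N\,|\la w_1,\eta\ra|\lesssim\cN^{1/2},\qquad N\eps^2\,|\la\cK w_1w_2',\eta\otimes\eta\ra|\lesssim\cN .
\end{equation}

Choose $c_0\in(0,1)$ such that $\vartheta\ne0$ on $\{|x|\le c_0\}$. Let $\theta$ be a smooth probability density supported in $\{|x|\le c_0/100\}$ with $\theta(0)>0$, and let $\theta_\eps=\eps^{-d}\theta(\cdot/\eps)$. For $\frac34\le k\le3$, let $\cG_k$ be the set of $(t,Z)$ with $t\in[0,T]$ and
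\begin{equation}\label{eq:good}
\max_i|v_i|\le kR,\quad \cN\le kH,\quad \min_x\theta_\eps*\varrho_N\ge\frac1{2k},\quad \max_x\frac1N\sum_i\theta_\eps(x-x_i)\la v_i\ra^{10}\le2k\!\int\!\la v\ra^{10}M .
\end{equation}
These sets are compact, and $\cG_k$ lies in the relative interior of $\cG_{k'}$ when $k<k'$. On $\cG_3$, for every ball $B$ with radius between $c_0\eps/4$ and $\eps$, and every affine function $\mathsf a$,
\begin{equation}\label{eq:cloud}
\int_{B\times\R^d}\la v\ra^{10}\ud\mu_N\lesssim\eps^d,\qquad\int_B|\mathsf a|^2\ud\varrho_N\gtrsim\eps^d\sup_B|\mathsf a|^2 .
\end{equation}
The first bound follows by covering $B$ with smaller balls. For the second, $B$ contains a ball of radius $c_0\eps/100$ on which $|\mathsf a|\ge\frac14\sup_B|\mathsf a|$, and that ball has $\varrho_N$-mass at least $c\eps^d$.

Let $\mathcal B_t$ be the set of $Z$ such that $\max|v_i|\le R$ and one of the last three conditions in \eqref{eq:good} fails for $k=3/4$.

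\begin{lemma}\label{lem:ld}
There are $c,C>0$ such that, for all $t\le T$,
\[
\int e^{c(\cN\wedge3H)}\ud Q_t\le e^{CA},\qquad Q_t(\mathcal B_t)\le e^{-cH}.
\]
\end{lemma}

\begin{proof}
We use Talagrand's inequality, in the following consequence of \cite{Bou}. Let $Y$ be a sum of $N$ i.i.d.\ centered vectors in a separable Hilbert space. Suppose each has norm at most $b$ and variance at most $s^2$ in every unit direction. Then for all $y>0$,
\[
\PP\big(\|Y\|\ge2\E\|Y\|+s\sqrt{2Ny}+Cby\big)\le e^{-y}.
\]
Take $Y=(N\eta^\beta)_\beta$ under $Q_t$. Since $\|\delta_x\|_*^2\lesssim L^{d-2}\log L\le A$, we have $\E\|Y\|^2\lesssim NA$ and $b^2\lesssim R^{20}A$. Since $\|\phi\|_{L^2}\le\|\phi\|^*$, we have $s\lesssim1$. By \eqref{eq:scales}, $b^2H\lesssim R^{20}\Lambda\le N$. Therefore
\[
Q_t\big(\cN\ge C(A+y)\big)\le e^{-y}\qquad\text{for }0<y\le3H .
\]
This proves the first claim. As $A\ll H$, it also gives $Q_t(\cN>\frac34H)\le e^{-cH}$.

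In the last two conditions of \eqref{eq:good} we may insert $\mathbf 1_{|v_i|\le R}$. At a fixed $x$, each expression is then a sum of independent nonnegative terms bounded by $CR^{10}/n$. The means are $1+o(1)$ and $\int\la v\ra^{10}M+o(1)$. By Bernstein's inequality, a deviation of fixed size has probability at most $2e^{-cn/R^{10}}$. We conclude with a net of $N^C$ points $x$ and \eqref{eq:scales}.
\end{proof}

\subsection{The fluctuating force}
Call a smooth vector field $g(t,z)$ \emph{admissible} if
\[
g=\eps b(t,x)+\eps^2P/h\qquad\text{on }\{|v|\le3R\},
\]
where $b$ is smooth uniformly in $L$ and $P$ is a polynomial of degree at most five, and if $g$ and its derivatives are polynomially bounded elsewhere. The field $g_0=v+\ell$ is admissible, since it equals $\nabla_vh/h$ on $\{|v|\le3R\}$. For admissible $g$ define
\begin{gather*}
\mathsf B(z,z')=-\eps^{-2}W_\eps(g-g'),\qquad \ff(z)=\int\mathsf B(z,z')\,\eta(\mathrm dz'),\qquad\bar\ff=\la\ff,\mu_N\ra,\\
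\cV[g]=-Q^{-1}\sum_i\dv_{v_i}\big(\ff(z_i)Q\big).
\end{gather*}
Since $W_\eps(0)=0$, we have $\cV[g]=N\eps^{-2}\la W_\eps:\nabla_vg+\ell\cdot W_\eps(g-g'),\mu_N\otimes\eta\ra$. The integrand has zero integral against $f(z)\ud v$, so $\mu_N$ may be replaced by $\eta$. After symmetrization,
\begin{equation}\label{eq:V}
\cV[g]=\frac N{2\eps^2}\big\la W_\eps:(\nabla_vg+\nabla_vg')+(g-g')\cdot W_\eps(\ell-\ell'),\ \eta\otimes\eta\big\ra .
\end{equation}

\begin{lemma}[Korn inequality]\label{lem:korn}
Let $(t,Z)\in\cG_3$ and $a\in(\R^d)^N$. There is a smooth field $\bar a$ on $\T^d$ such that
\[
\frac1{\eps^2N}\sum_i|a_i-\bar a(x_i)|^2+\sum_{j=1}^4\eps^{2j-2}\|\nabla^j\bar a\|_{L^2}^2\lesssim\cD(a).
\]
\end{lemma}

The proof is in Appendix \ref{sec:app}. Its consequence below is the main estimate of the paper.

\begin{lemma}\label{lem:force}
On $\cG_3$ we have $N|\bar\ff|^2\lesssim\cN$, and for every $a\in(\R^d)^N$,
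\[
\Big|\sum_i(\ff(z_i)-\bar\ff)\cdot a_i\Big|\lesssim\cN^{1/2}\big(N\cD(a)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\delta=(\cN/N)^{1/2}$ and $\cD=\cD(a)$. The kernel $\mathsf B$ is antisymmetric. It is a finite sum of terms $\cK w_1w_2'$, with $\cK$ regular and with weights $w_1,w_2$ bounded by $C\la v\ra^5$. The function $G(z)=\int\mathsf B(z,z')f(z')\ud z'$ is a weight. By antisymmetry, $\bar\ff=-\la G,\mu_N\ra=-\la G,\eta\ra$. So $|\bar\ff|\lesssim\delta$ by \eqref{eq:basic}.

Adding one vector to all the $a_i$ changes neither side of the claim. We may thus assume that the field of Lemma \ref{lem:korn} has mean zero. Then $\|\bar a\|^*+\|\bar a\|_\eps\lesssim\cD^{1/2}$. We split
\[
\frac1N\sum_i(\ff(z_i)-\bar\ff)\cdot a_i=\frac1N\sum_i\ff(z_i)\cdot(a_i-\bar a(x_i))+\la\ff\cdot\bar a,\mu_N\ra-\bar\ff\cdot\frac1N\sum_ia_i ,
\]
and show that each term is $O(\delta\cD^{1/2})$.

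By \eqref{eq:cloud}, \eqref{eq:sob} and \eqref{eq:ker}, $\|\ff\|_{L^2(\mu_N)}\lesssim\eps^{-1}\delta$. The factor $\eps$ in Lemma \ref{lem:korn} compensates this, which settles the first term. In the same way $\frac1N\sum|a_i|^2\lesssim\cD$, which settles the third.

For the second term, put $m=\frac12(\mu_N+f)$. Writing $\mu_N=f+\eta$ and using antisymmetry, we get
\[
\la\ff\cdot\bar a,\mu_N\ra=\iint\mathsf B(z,z')\cdot\big(\bar a(x)-\bar a(x')\big)\,m(\mathrm dz)\,\eta(\mathrm dz')-\la G\cdot\bar a,\eta\ra .
\]
The last term is $O(\delta\|\bar a\|^*)$. The double integral is a finite sum of terms $\la\phi\,w_2,\eta\ra$, where
\[
\phi(x')=\int\cK(x,x')w_1(z)\cdot\big(\bar a(x)-\bar a(x')\big)\,m(\mathrm dz).
\]
The first bound in \eqref{eq:cloud} also holds for $m$. Hence, for $j\le2$,
\[
\eps^j|\nabla^j\phi(x')|\lesssim\eps\sup_{B(x',\eps)}\big(|\nabla\bar a|+\eps|\nabla^2\bar a|\big).
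\]
By \eqref{eq:sob} and Lemma \ref{lem:korn}, $\|\phi\|_\eps\lesssim\eps\cD^{1/2}$. Then \eqref{eq:dual} gives $\|\phi\|^*\lesssim\cD^{1/2}$, as required.
\end{proof}

Fix a smooth $\zeta(t,Z)\in[0,1]$ that equals one near $\cG_2$ and vanishes outside $\cG_3$. Set
\[
\cV^\circ[g]=-Q^{-1}\sum_i\dv_{v_i}\big(\zeta\,(\ff(z_i)-\bar\ff)\,Q\big).
\]
Integration by parts and Lemma \ref{lem:force} give, for every smooth $w$,
\begin{equation}\label{eq:form}
\Big|\int\cV^\circ[g]\,w^2\ud Q\Big|\le\int N\cD(\nabla_vw)\ud Q+C\int(\cN\wedge3H)\,w^2\ud Q .
\end{equation}
No derivative of $\zeta$ appears in this bound. Since $\int\ell f=0$ and $|\dv_vG|\lesssim\la v\ra^{10}$, we also get from \eqref{eq:basic} and \eqref{eq:cloud} that
\begin{equation}\label{eq:VV}
\cV[g]-\cV^\circ[g]=-N\bar\ff\cdot\la\ell,\eta\ra+\la\dv_vG,\mu_N\ra=O(\cN)\qquad\text{on }\cG_2 .
\end{equation}

\subsection{Uniform estimates}
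Let $Z_t$ be the solution of \eqref{eq:dpd}. Let $E_t$ be the event that $(s,Z_s)\in\cG_1$ for all $s\le t$.

\begin{proposition}\label{prop:fk}
Let $g$ be admissible. There are $q_*,C<\infty$, depending on $g$ only through the bounds on its coefficients, such that for $t\le T$, $|\lambda|\le1/q_*$ and bounded measurable $\Psi\ge0$,
\[
\E\Big[\mathbf 1_{E_t}\Psi(Z_t)\exp\Big(\lambda\int_0^t\cV^\circ[g](s,Z_s)\ud s\Big)\Big]\le e^{CA}\|\Psi\|_{L^{q_*}(Q_t)} .
\]
\end{proposition}

\begin{proof}
The interaction part of $\cL^*Q$ equals
\[
\sum_i\dv_{v_i}\Big(\frac1{\eps^2N}\sum_jW_\eps(x_i-x_j)\big(g_0(z_i)-g_0(z_j)\big)Q\Big).
\]
Write $\mu_N=f+\eta$ in the inner sum, and use $\int g_0f\ud v=\int vf\ud v$. This gives
\[
\frac{\cL^*Q-\partial_tQ}Q=\cV[g_0]-N\Big\la\frac{\operatorname{Res}f}f,\mu_N\Big\ra .
\]
We have $\int\operatorname{Res}f=0$, and by Lemma \ref{lem:hilbert} the function $\eps^{-2}\operatorname{Res}f/f$ is a weight. So on $\cG_2$ the last term is $O(\sqrt N\eps^2\cN^{1/2})=O(\cN+A)$.

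We now localize. In the drift of $\cL$, replace each $v_i$ by a bounded smooth function that equals $v_i$ for $|v_i|\le4R$. The resulting generator $\tilde\cL$ has coefficients that are bounded with all their derivatives. It has the same carr\'e du champ, and its process agrees with $Z$ on $E_t$. The function
\[
U=Q^{-1}(\tilde\cL^*Q-\partial_tQ)-\cV^\circ[g_0]
\]
is bounded for fixed $L$, because the derivatives of $\log f$ are bounded. By \eqref{eq:VV}, $|U|\lesssim\cN+A$ on $\cG_2$. Choose a smooth $K\ge0$ that vanishes on $\cG_1$ and equals $\sup|U|$ outside $\cG_2$. Then everywhere
\begin{equation}\label{eq:U}
U-K\le C(\cN\wedge3H+A).
\end{equation}

By density we may take $\Psi\in C_b^\infty$ with $\inf\Psi>0$. Let $\Psi_s$ be given by the Feynman--Kac formula for
\[
\partial_s\Psi_s+\tilde\cL\Psi_s+(\lambda\cV^\circ[g]-K)\Psi_s=0,\qquad\Psi_t=\Psi .
\]
It is bounded below by a positive number, and it is bounded with all its derivatives. The expectation in the statement is at most $\int\Psi_0\ud P_0$. By \eqref{eq:init}, this is at most $e^{CA}\|\Psi_0\|_{L^2(Q_0)}$.

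Fix $q\ge2$ with $q|\lambda|\le1$, and put $w=\Psi_s^{q/2}$. Then
\begin{align*}
\partial_s\int\Psi_s^q\ud Q_s&=4\Big(1-\frac1q\Big)\int N\cD(\nabla_vw)\ud Q_s+\int\big(qK-U-\cV^\circ[g_0]-q\lambda\cV^\circ[g]\big)w^2\ud Q_s\\
&\ge-C\int(\cN\wedge3H+A)\,w^2\ud Q_s .
\end{align*}
Here we used \eqref{eq:U}, and \eqref{eq:form} twice. Let $\mathcal H$ be the entropy of the probability measure $w^2Q_s/\int w^2\ud Q_s$ relative to $Q_s$. By the Donsker--Varadhan inequality and Lemma \ref{lem:ld}, the last line is at least $-C_1(\mathcal H+A)\int w^2\ud Q_s$. The constant $C_1$ does not depend on $q$ or $\lambda$. On the other hand, $\partial_q\log\|\Psi_s\|_{L^q(Q_s)}=\mathcal H/q^2$.

Take $q(s)=2e^{C_1s}$ and $q_*=q(T)$. The two entropy terms cancel, and
\[
\frac{\mathrm d}{\mathrm ds}\log\|\Psi_s\|_{L^{q(s)}(Q_s)}\ge\frac{q'}{q^2}\mathcal H-\frac{C_1}q(\mathcal H+A)\ge-C_1A .
\]
Integration over $[0,t]$ finishes the proof.
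\end{proof}

Let $\tau=T\wedge\inf\{t:(t,Z_t)\notin\cG_1\}$.

\begin{lemma}\label{lem:stop}
We have $\PP(E_T)\to1$. For every admissible $g$,
\[
\E\Big[\mathbf 1_{E_T}\sup_{t\le T}\Big|\int_0^t\cV[g]\ud s\Big|^2\Big]\lesssim H^2 .
\]
\end{lemma}

\begin{proof}
By \textbf{(A3)}, \eqref{eq:init} and Lemma \ref{lem:ld}, with probability tending to one we have $\max|V_i(0)|\le R/2$ and $Z_0\notin\mathcal B_0$. We work on this event. If $E_T$ fails, one of the four conditions defining $\cG_1$ is an equality at time $\tau$.

Consider the first condition. Let $\Gamma_i=W_\eps*\varrho_N(x_i)$ and $J_i=\frac1N\sum_jW_\eps(x_i-x_j)v_j$. On $\cG_1$, \eqref{eq:cloud} gives $cI\le\Gamma_i\le CI$ and $|J_i|\le C$. So, for a small fixed $a>0$,
\[
\cL e^{a|v_i|^2}=\frac{2a}{\eps^2}\Big(-(1-2a)\,v_i\cdot\Gamma_iv_i+v_i\cdot(J_i+\eps^3F)+\tr\Gamma_i\Big)e^{a|v_i|^2}\le C\eps^{-2}.
\]
The probability that $\max|V_i(\tau)|=R$ is thus at most $Ne^{-aR^2}(e^{aR^2/4}+C\eps^{-2})$, which tends to zero.

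For the other three conditions, take a time grid of mesh $N^{-50}$. Before $\tau$, the drift and the diffusion matrix of each particle are $O(N)$. By the exponential martingale inequality, with probability tending to one, no particle moves by more than $N^{-20}$ in phase space within a grid step before $\tau$. The three quantities in \eqref{eq:good} are H\"older continuous in $(t,Z)$ for the maximum norm, with exponent $1/4$ and constant $O(N^4)$. For $\cN$ this follows from $\|\delta_x-\delta_{x'}\|_*\lesssim L|x-x'|^{1/4}$. Hence an equality at $\tau$ forces $Z_t\in\mathcal B_t$, together with $E_t$, at the preceding grid time $t$. By Proposition \ref{prop:fk} with $\lambda=0$ and Lemma \ref{lem:ld}, this has probability at most $CN^{50}e^{CA-cH/q_*}$. By \eqref{eq:scales} this tends to zero.

Finally, Proposition \ref{prop:fk} with $\Psi=1$ and $\lambda=\pm1/q_*$ gives
\[
\PP\Big(E_t,\ \Big|\int_0^t\cV^\circ[g]\ud s\Big|\ge C(A+y)\Big)\le2e^{-y},\qquad y>0 .
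\]
On $\cG_1$ we have $|\cV^\circ[g]|\lesssim\eps^{-4}H$ by \eqref{eq:V}, \eqref{eq:VV} and the bounds on $g$; in fact any bound by $N^{10}$ is enough here. So the supremum in $t$ may be taken over the grid, at the cost of $C\log N\lesssim A$. Together with \eqref{eq:VV}, this proves the second claim.
\end{proof}

\section{The SPDE Limit}\label{sec:limit}

In this section $\varphi$ is smooth and divergence free, and $m$ is a large fixed integer. All estimates are uniform over $\|\varphi\|_{C^m}\le1$.

\subsection{Corrected test functions}
For a polynomial $\Phi$ define
\begin{gather*}
I_\Phi=\eps^{-2}\big[W_\eps:(\nabla_v^2\Phi+\nabla_v^2\Phi')-(\nabla_v\Phi-\nabla_v\Phi')\cdot W_\eps(v-v')\big],\\
\cA^\eps\Phi=(\partial_t+\eps^{-1}v\cdot\nabla_x+\eps F\cdot\nabla_v)\Phi+\int I_\Phi(z,z')f(z')\ud z' .
\end{gather*}
It\^o's formula and the definition of the residual give
\begin{equation}\label{eq:ito}
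\mathrm d\big(\sqrt N\la\Phi,\eta\ra\big)=\sqrt N\Big(\la\cA^\eps\Phi,\eta\ra+\frac12\la I_\Phi,\eta\otimes\eta\ra-\la\Phi,\operatorname{Res}f\ra\Big)\ud t+\mathrm d\cM^\Phi ,
\end{equation}
where $\cM^\Phi$ is a continuous local martingale with
\begin{equation}\label{eq:qv}
\frac{\mathrm d}{\mathrm dt}[\cM^\Phi]=\eps^{-2}\big\la(\nabla_v\Phi-\nabla_v\Phi')\cdot W_\eps(\nabla_v\Phi-\nabla_v\Phi'),\ \mu_N\otimes\mu_N\big\ra .
\end{equation}
Let $\pi$ be the function of mean zero with $\nabla\pi=2Su-\mathbf P(2Su)$. We choose
\[
\Phi=\varphi\cdot v+\eps(\Theta_2-\pi)+\eps^2\Theta_3,\qquad\Theta_2=\frac{v\cdot Sv}{2\kappa},\qquad\Theta_3=\frac1{6\kappa^2}\sum_{i,j,k}\partial_j\partial_k\varphi_i\,\mathsf H_{ijk}.
\]
The terms $\Theta_2$ and $\Theta_3$ remove the fast kinetic modes, and $\pi$ removes the sound waves.

\begin{lemma}\label{lem:test}
We have $\cA^\eps\Phi=v\cdot\cA_t\varphi+O_{\rm pol}(\eps)$.
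\end{lemma}

\begin{proof}
All identities in this proof hold modulo $O_{\rm pol}(\eps)$. Since $\dv\varphi=0$, the transport part of $\cA^\eps\Phi$ is
\begin{equation}\label{eq:tr}
\eps^{-1}v\cdot Sv+3\kappa\Theta_3+\tfrac1{2\kappa}v\cdot\Delta\varphi-v\cdot\nabla\pi .
\end{equation}
The velocity moments of $f$ of orders zero, one and two are $1+O(\eps^2)$, $\eps u$ and $I+O(\eps^2)$. By \eqref{eq:iso} and the evenness of $W_\eps$,
\[
\int I_{\varphi\cdot v}f'=\eps^{-2}\int(\varphi'-\varphi)\cdot W_\eps(\rho'v-\eps u')\ud x'=\nu_0\,v\cdot\Delta\varphi .
\]
For the correctors we use the formula
\[
\eps^2\int I_\Theta f'=\big[\Gamma:\nabla_v^2\Theta-\nabla_v\Theta\cdot(\Gamma v-J)\big]+\int\big[W_\eps:\nabla_v^2\Theta'+\nabla_v\Theta'\cdot W_\eps(v-v')\big]f' .
\]
Take $\Theta=\Theta_2$, so that $\nabla_v\Theta=Sv/\kappa$. As $\tr S=0$, the first bracket is $-v\cdot Sv+\eps v\cdot Su+O_{\rm pol}(\eps^2)$. In the integral, the two terms $\tr(S'W_\eps)/\kappa$ cancel, and $\eps v\cdot Su+O_{\rm pol}(\eps^2)$ remains. Hence
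\[
\int I_{\eps\Theta_2}f'=-\eps^{-1}v\cdot Sv+2v\cdot Su .
\]
Take $\Theta=\Theta_3$. Now $f$ may be replaced by $M$. The first bracket becomes $\kappa\mathsf O\Theta_3$. The integral vanishes, because $\nabla_v^2\Theta_3$ is orthogonal to constants and $\nabla_v\Theta_3$ is orthogonal to affine functions. Hence $\int I_{\eps^2\Theta_3}f'=-3\kappa\Theta_3$.

Adding these three contributions to \eqref{eq:tr} gives $v\cdot(\nu\Delta\varphi+2Su-\nabla\pi)$.
\end{proof}

Put $\cM^N_t(\varphi)=\cM^\Phi_{t\wedge\tau}$, and define $\cR^N$ by
\begin{equation}\label{eq:dec}
\xi^N_t(\varphi)=\xi^N_0(\varphi)+\int_0^t\xi^N_s(\cA_s\varphi)\ud s+\cM^N_t(\varphi)+\cR^N_t(\varphi).
\end{equation}
Both $\cM^N$ and $\cR^N$ are linear in $\varphi$.

\begin{lemma}\label{lem:rem}
We have
\[
\E\Big[\mathbf 1_{E_T}\sup_{t\le T}|\cR^N_t(\varphi)|^2\Big]^{1/2}\lesssim\frac H{\sqrt\Lambda}+\eps\sqrt H+\eps^2\sqrt\Lambda\longrightarrow0 .
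\]
\end{lemma}

\begin{proof}
The momentum of $f$ is $\eps u$, so $\xi^N(\varphi)=\sqrt N\la\varphi\cdot v,\eta\ra$. We compare \eqref{eq:ito} with \eqref{eq:dec} on $E_T$. By \eqref{eq:basic}, the difference $\Phi-\varphi\cdot v$ and the error in Lemma \ref{lem:test} contribute $O(\eps\sqrt H)$.

Since $r_2$ is even in $v$, Lemma \ref{lem:hilbert} gives $\la\Phi,\operatorname{Res}f\ra=O(\eps^3)$. This contributes $O(\sqrt N\eps^3)=O(\eps^2\sqrt\Lambda)$.

It remains to bound the quadratic term. The field $g=\eps\nabla_v\Phi$ is admissible. Inserting $\ell=g_0-v$ in \eqref{eq:V} gives
\[
\frac{N\eps}2\la I_\Phi,\eta\otimes\eta\ra=\cV[g]-\frac N{2\eps^2}\big\la(g-g')\cdot W_\eps(g_0-g_0'),\ \eta\otimes\eta\big\ra .
\]
The function $\eps^{-4}(g-g')\cdot W_\eps(g_0-g_0')$ is a finite sum of regular kernels times weights. By \eqref{eq:basic}, the last term is $O(\cN)=O(H)$. The quadratic term in \eqref{eq:ito} therefore equals $\Lambda^{-1/2}(\cV[g]+O(H))$, and Lemma \ref{lem:stop} bounds its time integral. The three errors tend to zero by \eqref{eq:scales}.
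\end{proof}

\subsection{Tightness}
The next lemma is the fluctuation--dissipation relation.

\begin{lemma}\label{lem:qv}
Uniformly for $t<\tau$, we have $\frac{\mathrm d}{\mathrm dt}[\cM^N(\varphi)]=2\nu\|\nabla\varphi\|_{L^2}^2+o(1)$.
\end{lemma}

\begin{proof}
The integrand in \eqref{eq:qv}, including the factor $\eps^{-2}$, is a finite sum of regular kernels times weights. By \eqref{eq:dual} and \eqref{eq:basic}, replacing $\mu_N$ by $f$ costs $O((H/\Lambda)^{1/2})$. For $x-x'=\eps y$,
\[
\eps^{-1}(\nabla_v\Phi-\nabla_v\Phi')=(y\cdot\nabla)\varphi(x)+\kappa^{-1}S(x)(v-v')+O\big(\eps\la v\ra^2+\eps\la v'\ra^2\big).
\]
We integrate against $f\otimes f$ and use \eqref{eq:iso}. The limit is
\[
\iint\Big(\vartheta(y)^2(y\cdot Sy)^2+\frac2{\kappa^2}|S\sigma(y)|^2\Big)\ud y\ud x=\Big(4\nu_0+\frac2\kappa\Big)\|S\|_{L^2}^2=2\nu\|\nabla\varphi\|_{L^2}^2 .\qedhere
\]
\end{proof}

Let $(\varphi_k)$ be the real trigonometric basis of divergence free fields, indexed by frequency with bounded multiplicity. We have $\|\varphi_k\|_{C^m}\lesssim\la k\ra^m$. Fix $\gamma_0>m+d/2$. Summing over $k$, we obtain three facts.
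\begin{enumerate}
\item By Lemmas \ref{lem:stop} and \ref{lem:rem}, $\cR^N\to0$ in probability in $C([0,T];H^{-\gamma_0})$.
\item By Lemma \ref{lem:qv} and the Burkholder--Davis--Gundy inequality, $\E\|\cM^N_t-\cM^N_s\|_{H^{-\gamma_0}}^4\lesssim|t-s|^2$.
\item By independence at time zero, $\E\|\xi_0^N\|_{H^{-\gamma_0}}^2\lesssim1$.
\end{enumerate}
By Kolmogorov's criterion and compact embedding, the laws of $(\xi_0^N,\cM^N)$ are tight in $H^{-\gamma_0-1}\times C([0,T];H^{-\gamma_0-1})$.

\subsection{Characterization of the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \textbf{(A3)} and Lyapunov's central limit theorem, $\xi_0^N(\varphi)$ converges in law to a centered Gaussian variable of variance $\|\varphi\|_{L^2}^2$.

Let $\psi_s$ be a step function of time with values in smooth divergence free fields. Put $\mathsf M_t=\int_0^t\mathrm d\cM^N_s(\psi_s)$. By Lemmas \ref{lem:stop} and \ref{lem:qv}, $[\mathsf M]_T$ is bounded and converges in probability to $2\nu\int_0^T\|\nabla\psi_s\|_{L^2}^2\ud s$. The exponential martingale gives
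\[
\E\exp\big(\mathrm i\xi_0^N(\varphi)+\mathrm i\mathsf M_T+\tfrac12[\mathsf M]_T\big)=\E\exp\big(\mathrm i\xi_0^N(\varphi)\big).
\]
Passing to the limit identifies all finite dimensional distributions. So $(\xi_0^N,\cM^N)$ converges in law to the independent pair $(\xi_0,\cM)$. Consequently $\Xi^N=\xi_0^N+\cM^N+\cR^N$ converges in law to $\Xi=\xi_0+\cM$ in $C([0,T];H^{-\gamma_0-1})$.

Let $\mathsf Q_{s,t}\varphi=\varphi_s$ be the solution of the backward equation in Proposition \ref{prop:gauss}. This is a heat equation with a smooth first order perturbation. By the energy estimate, $\mathsf Q_{s,t}$ is strongly continuous and uniformly bounded on divergence free fields in every $H^k$, $k\geq0$. Testing \eqref{eq:dec} with $\varphi_s$ gives
\[
\xi^N_t(\varphi)=\Xi^N_t(\varphi)+\int_0^t\Xi^N_s(\cA_s\mathsf Q_{s,t}\varphi)\ud s .
\]
The same formula, with $\Xi$ in place of $\Xi^N$, is equivalent to \eqref{eq:weak}. This proves existence and uniqueness for \eqref{eq:spde}. The formula defines a bounded linear map from $C([0,T];H^{-\gamma_0-1})$ to $C([0,T];H^{-\gamma_0-3})$. The continuous mapping theorem now gives the result for $\gamma\ge\gamma_0+3$.
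\end{proof}

\subsection{Gaussianity}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
The process $\xi$ is a linear image of the Gaussian pair $(\xi_0,\cM)$, and $\xi_t(\varphi)=\xi_0(\varphi_0)+\int_0^t\mathrm d\cM_s(\varphi_s)$. Its variance is $\|\varphi_0\|_{L^2}^2+2\nu\int_0^t\|\nabla\varphi_s\|_{L^2}^2\ud s$. The backward equation gives
\[
\frac{\mathrm d}{\mathrm ds}\|\varphi_s\|_{L^2}^2=2\nu\|\nabla\varphi_s\|_{L^2}^2+2\int(\varphi_s\otimes\varphi_s):\nabla u_s\ud x .
\]
Integrating over $[0,t]$ yields the stated formula.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:korn}}\label{sec:app}

A rigid motion is a map $x\mapsto b+\Omega x$ with $\Omega$ skew symmetric.

\emph{Step 1: one ball.} Let $B$ have radius $c_0\eps/2$. Let $(\mathsf x,\mathsf a)$ and $(\mathsf x',\mathsf a')$ be independent copies of $(x_i,a_i)$, with $i$ uniform among the particles in $B$. Choose the origin so that $\E\mathsf x=0$. By \eqref{eq:cloud}, $\varrho_N(B)\asymp\eps^d$, and the matrix $\Sigma=\E\,\mathsf x\otimes\mathsf x$ satisfies $\Sigma\ge c\eps^2I$.

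The variable $e=(\mathsf x-\mathsf x')\cdot(\mathsf a-\mathsf a')$ does not change when a rigid motion of $\mathsf x$ is subtracted from $\mathsf a$. Subtract the one that is closest in $L^2$. Then $\E\mathsf a=0$, and $\mathsf S=\E\,\mathsf a\otimes\mathsf x$ is symmetric. Write
\[
e=(\mathsf x\cdot\mathsf a+\mathsf x'\cdot\mathsf a')-(\mathsf x\cdot\mathsf a'+\mathsf x'\cdot\mathsf a).
\]
The second bracket has conditional mean zero given either copy, so it is orthogonal to the first. Hence
\[
\E e^2\ge\E(\mathsf x\cdot\mathsf a'+\mathsf x'\cdot\mathsf a)^2=2\E\,\mathsf a\cdot\Sigma\mathsf a+2\tr(\mathsf S^2)\ge c\eps^2\E|\mathsf a|^2 .
\]
For $x_i,x_j\in B$ we have $(\sigma_\eps(x_i-x_j)\cdot(a_i-a_j))^2\gtrsim\eps^{-d-2}((x_i-x_j)\cdot(a_i-a_j))^2$. We have thus found a rigid motion $r_B$ with
\begin{equation}\label{eq:local}
\mathcal E_B:=\frac1N\sum_{x_i\in B}|a_i-r_B(x_i)|^2\lesssim\frac1{N^2}\sum_{x_i,x_j\in B}\big(\sigma_\eps(x_i-x_j)\cdot(a_i-a_j)\big)^2 .
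\end{equation}

\emph{Step 2: patching.} Take a family of such balls, with bounded overlap, such that the concentric balls of radius $c_0\eps/8$ cover $\T^d$. By \eqref{eq:local}, $\sum_B\mathcal E_B\lesssim\eps^2\cD(a)$. Let $(\chi_B)$ be a smooth partition of unity, with $\chi_B$ supported in the concentric ball of radius $c_0\eps/4$ and $|\nabla^j\chi_B|\lesssim\eps^{-j}$. Put $\bar a=\sum\chi_Br_B$. By convexity,
\[
\frac1N\sum_i|a_i-\bar a(x_i)|^2\le\sum_B\mathcal E_B\lesssim\eps^2\cD(a).
\]

If the supports of $\chi_B$ and $\chi_{B'}$ meet, then $B\cap B'$ contains a ball of radius $c_0\eps/4$. Apply \eqref{eq:cloud} on this ball to the components of the affine map $r_B-r_{B'}$. This gives
\[
\sup_{B\cup B'}\big(|r_B-r_{B'}|+\eps|\nabla(r_B-r_{B'})|\big)^2\lesssim\eps^{-d}(\mathcal E_B+\mathcal E_{B'}).
\]
On the support of $\chi_{B'}$ write $\bar a=r_{B'}+\sum_B\chi_B(r_B-r_{B'})$. The symmetric gradient of $r_{B'}$ vanishes, and so do its derivatives of order two and higher. Summing over $B'$, we obtain
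\[
\|\nabla\bar a+\nabla\bar a^{\mathsf T}\|_{L^2}^2+\sum_{j=2}^4\eps^{2j-2}\|\nabla^j\bar a\|_{L^2}^2\lesssim\eps^{-2}\sum_B\mathcal E_B\lesssim\cD(a).
\]
On the torus, $\|\nabla\bar a+\nabla\bar a^{\mathsf T}\|_{L^2}^2=2\|\nabla\bar a\|_{L^2}^2+2\|\dv\bar a\|_{L^2}^2$. This gives the term $j=1$ and completes the proof. \qed

\end{document}
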